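\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\fl}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\eop}{\hspace*{\fill}$\Box$\par}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\para}[1]{\par\vspace{1ex}\refstepcounter{para}\label{#1}%
  {\bf(\thepara)}\qquad}
\newcommand{\pref}[1]{(\ref{#1})}
\begin{document}
\title{Faces with a simple vertex\\ and simplex quotients of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every convex polytope of dimension at least
$C_\eps k^{4+\eps}$ has a $k$-dimensional face with a simple vertex.
The dimension required is at least quadratic in $k$.
As a consequence, a polytope of large dimension has a $k$-simplex as a
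quotient at {\em every} level of its face lattice, with the possible
exception of the two extreme ones. This settles a conjecture of Perles in a
form which prescribes the position of the simplex.
\end{abstract}

%
%
\section{Introduction}\label{intro}

\para{intro-setup}
If $G\leq F$ are faces of a convex polytope $P$, then the interval between
them is the face lattice of a polytope $F/G$, called a {\em quotient} of $P$.
Perles conjectured that every polytope of sufficiently large dimension has a
$k$-simplex among its quotients, cf.\ \cite{MKK}, \cite{Ka2}. For $k=3$, this
was proved by Meisinger, Kleinschmidt, and Kalai in \cite{MKK}.

The conjecture says nothing about the position of the interval, and hence
nothing about the faces of $P$ of any fixed dimension. The cube shows that we
cannot insist on $G=\emptyset$. The next possibility is that $G$ is a vertex.
Then $F/G$ is a simplex if and only if $G$ is a {\em simple vertex} of $F$,
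i.e.\ it lies on exactly $\dim F$ edges of $F$. Our main result says that
this possibility always occurs.

{\bf Theorem} (cf.\ \pref{main-thm})
{\em For every $\eps>0$ there is a constant $C$ such that, for all $k\geq2$,
every convex polytope of dimension at least $C\,k^{4+\eps}$ has a
$k$-dimensional face with a simple vertex.}

The exponent cannot be taken smaller than $2$. The theorem determines all
levels at which simplex quotients are unavoidable: if $d=\dim P$ is large,
then they occur with $\dim G=j$ for each $j=0,\dots,d-k-2$, whereas the two
remaining values of $j$ can be avoided.

The theorem is also a common consequence of both alternatives in Kalai's
{\em cube--simplex conjecture} \cite{Ka1}, which predicts a $k$-face that is
a simplex or combinatorially a cube. Kalai proved this for $k=2$. For simple
polytopes, it was recently obtained by De Loera, Fang, Guo, Lu, and Zheng
in \cite{DFGLZ}. We do {\em not} prove the cube--simplex conjecture. By
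\cite{DFGLZ}, it is equivalent to the existence of large faces {\em all} of
whose vertices are simple, and our method controls only one of them.

\para{intro-contents}
The proof compares the number of vertices of a suitable face with the number
of its facets.

In \S\ref{weights} we derive a vanishing statement from Karu's hard Lefschetz
theorem. It leads to inequalities between the numbers of chains of faces of
different types.

In \S\ref{simplices} we show that a polytope in which any $s$ facets meet has
an $s$-simplex as a face. Thus, in a counterexample to the theorem, each face
would have exponentially many vertices, and each vertex would be cut out by
boundedly many facets.

In \S\ref{main} we find a face with only polynomially many facets, which is
incompatible with these two properties. This depends on an estimate for the
number of flags, whose proof occupies \S\ref{flags}.

Finally, \S\ref{appl} contains the applications to quotients and to the
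cube--simplex conjecture.

%
%
\section{Inequalities for chains of faces}\label{weights}

\para{weights-not}
All polytopes are convex; they need not be rational. The empty set and $P$
itself count as faces of $P$. We use the {\em rank} $\rk P:=\dim P+1$, so
that $\rk F/G=\rk F-\rk G$. The empty polytope is regarded as a simplex. We
write $G\lessdot F$ if $G$ is a facet of $F$, and $G\vee F$ for the smallest
face containing both $G$ and $F$. The number of faces of rank $a$ is denoted
by $w_a(P)$. A {\em flag} is a maximal chain of faces, and $\fl(P)$ is the
number of flags.

Recall that a face of $P$ has at most as many facets as $P$. Dually, $P/G$
has at most as many vertices as $P$. In particular,
$\fl(P)\leq w_1(P)^{\rk P}$.

\para{weights-IH}
Let $K\subseteq V$ be the cone over a polytope of rank $n=\dim V\geq2$.
Orienting its faces, we obtain incidence numbers $[G:F]=\pm1$ for
$G\lessdot F$. Let $S:=\Sym V$, with $V$ in degree one.

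The proper faces of the dual cone $K^\vee$ are the $K^\vee\cap G^\perp$, with
$G$ running through the non-zero faces of $K$. The projection along an
interior vector $p$ of $K^\vee$ turns them into a complete fan of dimension
$n-1$. The global polynomial functions on this fan form the ring
$S_0:=\Sym(p^\perp)$. Any $\omega\in V$ with $\langle\omega,p\rangle=1$
becomes a strictly convex, piecewise linear function, and $S=S_0[\omega]$.

Denote by $L_G$ the stalk of the minimal extension sheaf of this fan at the
cone corresponding to $G$, and by $\Gamma$ its module of global sections. We
use the following facts. The first two are from \cite{BBFK} and \cite{BL},
and the third is a consequence of the hard Lefschetz theorem \cite{Kr}.
\begin{itemize}
\item[(i)]
$L_G$ is a free, graded module over $S/(\spn G)S$. It vanishes in negative
degrees and equals $\R\cdot1$ in degree zero. For $G\leq F$, the restriction
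$L_G\to L_F$ is $S$-linear and preserves $1$.
\item[(ii)]
$\Gamma$ is free over $S_0$. With $C^b:=\bigoplus_{\dim G=b}L_G$ and with the
differential $\delta$ given by the incidence numbers, the complex
$0\to\Gamma\to C^1\to\dots\to C^n\to0$ is exact.
\item[(iii)]
On $IH:=\Gamma/p^\perp\Gamma$, the multiplication $\omega:IH^i\to IH^{i+1}$
is injective for $2i<n-1$.
\end{itemize}

\para{weights-van}
For rational cones, closely related vanishing theorems were obtained by Kim
and Venkatesh in their study of the Ishida complex, cf.\ \cite{KV1},
\cite{KV2}.

{\bf Proposition:}
{\em Let $1\leq a\leq n/2$. Assume that, for each $a$-dimensional face
$G\leq K$, we are given an element $z_G\in\Lambda^a\spn G$ such that
\[
\sum_{G\lessdot F}[G:F]\,z_G=0
\quad\mbox{for every $(a+1)$-dimensional face $F$.}
\]
Then all $z_G$ vanish.}

{\bf Proof:}
Consider the double complex $C^b\otimes\Lambda^cV$, equipped with $\delta$
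and with the Koszul differential $\partial$. It carries an internal grading
in which $\Lambda^cV$ has degree $c$; we work in internal degree $a$. By
(ii), the cohomology of the total complex at $b-c=0$ is
\[
\Tor_1^S(\Gamma,\R)_a=\ker\big[\omega:IH^{a-1}\to IH^a\big],
\]
and this is zero by (iii).

The element $z:=(1\otimes z_G)_G\in C^a\otimes\Lambda^aV$ is killed by
$\partial$, because $\spn G$ annihilates $L_G$. By assumption, it is also
killed by $\delta$. Hence $z$ is the total differential of some $y=\sum_by_b$
with $y_b\in C^b\otimes\Lambda^{b+1}V$. For degree reasons, any such $y$
satisfies $y_b=0$ for $b\geq a$.

If $y\neq0$, let $b<a$ be minimal with $y_b\neq0$. Then $\partial y_b=0$.
By (i), the $S$-module $C^b$ has projective dimension $b$, so
$y_b=\partial u$ for some $u$. Changing $y$ by the total differential of
$\pm u$ removes $y_b$ and affects, apart from this, only $y_{b+1}$. After
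finitely many steps we reach $y=0$, hence $z=0$.
\eop

\para{weights-ineq}
{\bf Proposition:}
{\em If $P$ has rank $n\geq1$ and $0\leq a\leq b\leq\lfloor n/2\rfloor+1$,
then $w_a(P)\leq4^n\,w_b(P)$.}

{\bf Proof:}
We may assume that $1\leq a<b$. Let $K\subseteq V$ be the cone over $P$, and
fix a scalar product on $V$. For a face $F\leq K$, we regard the Lebesgue
measure $\mu_F$ of $F$ as a distribution on $V$. If $n_{G,F}\in\spn F$ is the
inner unit normal of $G\lessdot F$, then the divergence theorem says that
\[
\partial_v\,\mu_F=\sum_{G\lessdot F}\langle v,n_{G,F}\rangle\,\mu_G
\qquad\mbox{for }v\in\spn F.
\]
Let $1\leq c\leq n/2$. We claim that these derivatives, taken over all $F$ of
dimension $c+1$, span the space $\bigoplus_{\dim G=c}\R\mu_G$. A linear form
annihilating them is a family of numbers $\lambda_G$ with
$\sum_{G\lessdot F}\lambda_G\,n_{G,F}=0$ for every $F$. Let $e_G$ be the
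positively oriented unit vector in $\Lambda^c\spn G$. Up to a sign depending
only on $F$, the Hodge star operator of $\spn F$ sends $n_{G,F}$ to
$[G:F]\,e_G$. Hence Proposition \pref{weights-van} applies to
$z_G:=\lambda_Ge_G$ and proves the claim.

Using the claim for $c=a,\dots,b-1$, we see that the linearly independent
measures $\mu_G$ with $\dim G=a$ lie in the span of the derivatives of order
$b-a$ of the $\mu_F$ with $\dim F=b$. It remains to note that
$\dim\Sym^{b-a}V\leq4^n$.
\eop

\para{weights-chains}
Let $P$ have rank $m\geq1$. A {\em $T$-chain} is a sequence of faces
$F_1\leq\dots\leq F_T$, with repetitions allowed. Its {\em type} is the
sequence $r=(r_1,\dots,r_T)$ of ranks. We write $w_r(P)$ for the number of
$T$-chains of type $r$, and $N_T(P)$ for the number of all $T$-chains.
Since a flag contains exactly one chain of each type, we have
\[
\fl(P)\;\geq\;w_r(P)\cdot\min\{\fl(F)\,|\;F\leq P,\ \rk F=r_1\}.
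\tag{1}
\]
We now apply Proposition \pref{weights-ineq} to the intervals of a chain. This
is an instance of Kalai's convolution of inequalities, which is also the basis
of \cite{Ka1} and \cite{MKK}.

{\bf Corollary:}
{\em (a) $P$ has a face of rank at least $\sqrt m$ with at most $4^{m^3}$
flags.\\
(b) For every $T\geq1$ there is a constant $D$, depending only on $T$, such
that $N_T(P)\leq D^m\,w_r(P)$ for some type $r$ with $r_1\geq m/(2T+2)$.}

{\bf Proof:}
Put $r_0:=0$ and $r_{T+1}:=m$, and call $a_i:=r_i-r_{i-1}$ the gaps of $r$.
If $a_i\leq a_{i+1}$ and $a_{i+1}>0$, then a {\em move} changes $r_i$ so that
the $i$-th gap becomes $\lfloor(a_i+a_{i+1})/2\rfloor+1$. This raises $r_i$ by
more than $(a_{i+1}-a_i)/2$. Proposition \pref{weights-ineq}, applied to the
quotients $F_{i+1}/F_{i-1}$ (with $F_0=\emptyset$ and $F_{T+1}=P$), shows that
the new type $r'$ satisfies $w_r(P)\leq4^m\,w_{r'}(P)$.

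(a) Start with the type $(1,\dots,m)$ and move as long as possible. Since
$\sum_ir_i\leq m^2$, there are at most $m^2$ moves. Hence the final type $r$
satisfies $\fl(P)\leq4^{m^3}w_r(P)$. Its positive gaps form a strictly
decreasing initial segment, so $m\leq r_1^2$. Now use (1).

(b) There are at most $(m+1)^T\leq2^{Tm}$ types. Start with one for which
$w_r(P)$ is maximal. Some gap is always at least $m/(T+1)$. Thus, as long as
$a_1<m/(2T+2)$, there is an $i$ with $a_{i+1}-a_i>m/(2T(T+1))$, and we make
the corresponding move. Since $\sum_ir_i\leq Tm$, this happens at most
$4T^2(T+1)$ times.
\eop

%
%
\section{Facets with a common point}\label{simplices}

\para{simplices-prop}
The next proof chooses a vertex which is as close as possible to a facet. This
device is familiar from Kelly's proof of the Sylvester--Gallai theorem and from
Shannon's construction \cite{Sh} of simplicial cells in hyperplane arrangements.
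The additional linear form $\lambda$ makes it possible to iterate it inside a
single cone.

{\bf Proposition:}
{\em Let $K$ be a pointed, polyhedral cone, $\lambda$ a linear form, and
$s\geq0$. Assume that $K$, as well as every intersection of at most $s$ facets
of $K$, contains a point where $\lambda>0$. Then $K$ has a simplicial face $C$
of dimension $s+1$ such that $\lambda>0$ on $C\setminus\{0\}$.}

{\bf Proof:}
Since $K$ is pointed, $\lambda$ is positive on some extremal ray. This settles
the case $s=0$, and we proceed by induction.

Let $H=K\cap[h=0]$ be a facet which does not contain this ray, with $h\geq0$
on $K$. Then the pointed polyhedron $\Pi:=K\cap[\lambda=1]$ has a vertex where
$h>0$. Among all such vertices, we choose $v$ with $h(v)$ minimal. Let $K'$ be
the tangent cone of $\Pi$ at $v$.

Each facet of $K'$ is induced by a facet of $K$ containing $v$. Given at most
$s-1$ of the latter, the assumption provides a point $p\in\Pi$ which lies on
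all of them and on $H$. Then $p-v$ belongs to the corresponding facets of $K'$,
and $-h(p-v)=h(v)>0$. Hence, the induction hypothesis applies to $K'$ and
$-h$. We obtain a simplicial face $C'\leq K'$ of dimension $s$ with $h<0$ on
$C'\setminus\{0\}$.

Let $\Sigma:=\Pi\cap(v+C')$ be the corresponding face of $\Pi$. Along its $s$
edges at $v$, the function $h$ decreases strictly. Since $h\geq0$ on $\Pi$,
these edges are bounded. By the choice of $v$, their endpoints $v_1,\dots,v_s$
lie on $H$. Thus
\[
\Sigma\;\subseteq\;(v+C')\cap[h\geq0]\;=\;
\mbox{conv}(v,v_1,\dots,v_s)\;\subseteq\;\Sigma,
\]
i.e.\ $\Sigma$ is an $s$-simplex. Being a bounded face of $\Pi$, it spans a face
$C$ of $K$ on which $\lambda$ is positive outside the origin.
\eop

\para{simplices-cor}
{\bf Corollary:}
{\em Let $E$ be a non-empty polytope, and let $k,\ell\geq2$.
\begin{itemize}
\item[(a)]
If any $s$ or fewer facets of $E$ have a common point, then $E$ has an
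$s$-simplex as a face.
\item[(b)]
If no face of $E$ is an $\ell$-simplex, then $E$ has at least
$e^{(\dim E)/\ell}$ vertices.
\item[(c)]
If $E$ has $n$ facets, then all but at most $n^{k-1}$ vertices of $E$ are
simple vertices of some $k$-dimensional face.
\end{itemize}}

{\bf Proof:}
(a) Apply the proposition to the cone over $E$, with $\lambda$ positive on $E$.

(b) Let $\dim E\geq1$. By (a), there are at most $\ell$ facets without a common
vertex. One of them, say $H$, misses at least $w_1(E)/\ell$ vertices. Hence
$w_1(E)\geq\frac{\ell}{\ell-1}\,w_1(H)\geq e^{1/\ell}\,w_1(H)$, and we conclude
by induction.

(c) We may assume that $\dim E\geq1$. Suppose that the vertex $v$ is simple in
no $k$-face, i.e.\ that its tangent cone has no simplicial face of dimension
$k$. Apply the proposition to this cone, with $s=k-1$ and with $\lambda$
positive outside the apex. It follows that $\{v\}$ is the intersection of $k-1$
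facets of $E$, not necessarily distinct.
\eop

{\bf Remark:}
A product of $s$-simplices satisfies the assumption of (a) and has no
$(s+1)$-simplex as a face. For $s=2$, part (a) says that a polytope of
positive dimension without triangles has two disjoint facets. This goes back to
Blind and Blind \cite{BB}, who also proved that such a polytope has at least
$2^{\dim E}$ vertices.

%
%
\section{The simple vertex theorem}\label{main}

\para{main-flags}
To play off (b) against (c) in Corollary \pref{simplices-cor}, we need a face
with subexponentially many facets. Corollary \pref{weights-chains}(a) is too
weak for this. Part (b) of that corollary loses much less, but it applies only
to chains of bounded length. The following estimate says that such chains
already account for most of the logarithm of the number of flags.

{\bf Theorem:}
{\em For every $T\geq1$ there is a constant $c_T$ with the following property.
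Let $Q$ be a polytope of rank $m\geq2$ with at most $e^x$ vertices, or with at
most $e^x$ facets, where $x\geq c_T\log m$. Then, with $\theta:=(3/4)^T$,
\[
\fl(Q)\;\leq\;e^{3\theta xm}\,N_T(Q).
\]}

The important point is that $\theta$ decreases exponentially in $T$, while the
rank in Corollary \pref{weights-chains}(b) decreases only like $1/T$. The proof
is independent of the rest of the paper and is given in \S\ref{flags}.

\para{main-facets}
{\bf Proposition:}
{\em For every $\delta>0$ there is a constant $c$ such that, for all $m\geq2$,
every polytope $P$ of rank at least $c\,m^{2+\delta}$ has a face of rank $m$
with at most $m^c$ facets.}

{\bf Proof:}
For $1\leq m\leq\rk P$, let $\nu(m)$ be the smallest number of facets of a face
of $P$ of rank $m$. This function is non-decreasing, and every face $F$
satisfies $\fl(F)\geq\prod_{j\leq\rk F}\nu(j)$. Corollary
\pref{weights-chains}(a), applied to a face of rank $M^2$, yields
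\[
\nu(M)\leq4^{M^6}\qquad\mbox{if }\rk P\geq M^2.
\tag{2}
\]

Put $A:=6+12/\delta$. We fix $T$ so large that $q:=4T+4$ and $\theta=(3/4)^T$
satisfy $3\theta q\leq q^{-A}$. Assume that $m\geq2$ and $\rk P\geq qm$. Let $E$
be a face of rank $qm$ with $\nu(qm)$ facets, and put
$x:=\log\nu(qm)+c_T\log(qm)$. Corollary \pref{weights-chains}(b) provides a type
$r$ with $r_1\geq2m$ and $N_T(E)\leq D^{qm}w_r(E)$. Each face of rank $r_1$ has
at least $\nu(m)^m$ flags. Hence, by (1) and Theorem \pref{main-flags},
\[
\nu(m)^m\,w_r(E)\;\leq\;\fl(E)\;\leq\;e^{3\theta xqm}\,D^{qm}\,w_r(E).
\]
With a constant $c'$ depending only on $\delta$, this gives
\[
\log\nu(m)\;\leq\;q^{-A}\log\nu(qm)+c'\log(qm).
\tag{3}
\]

Now let $\rk P\geq q^2m^{2+\delta}$. Choose $j$ minimal with
$q^j\geq m^{\delta/2}$, and put $M:=q^jm$. Then $M^2\leq\rk P$. Using (3) $j$
times, and then (2), we obtain
\[
\log\nu(m)\;\leq\;q^{-Aj}M^6\log4+c'\sum_{i\geq0}q^{-Ai}\log(q^{i+1}m).
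\]
Here $q^{-Aj}M^6=q^{-12j/\delta}m^6\leq1$, and the sum is bounded by a constant
multiple of $\log m$.
\eop

\para{main-thm}
{\bf Theorem:}
{\em For every $\eps>0$ there is a constant $C$ such that the following holds
for all $k,\ell\geq2$. Every polytope $P$ of dimension at least
$C\,(k\ell)^{2+\eps}$ has an $\ell$-simplex as a face, or it has a
$k$-dimensional face with a simple vertex.}

Since the vertices of a simplex are simple, the case $\ell=k$ implies the
theorem stated in \pref{intro-setup}.

{\bf Proof:}
Choose $\delta>0$ with $(1+\delta)(2+\delta)\leq2+\eps$, and let $c$ be the
constant of Proposition \pref{main-facets}. If $C'$ is large enough in terms of
$\delta$, then $m:=\lceil C'(k\ell)^{1+\delta}\rceil$ satisfies
\[
m-1\;>\;c\,k\ell\,\log m
\]
for all $k,\ell\geq2$. If $C$ is large enough, then $\rk P\geq c\,m^{2+\delta}$.
Hence $P$ has a face $E$ of dimension $m-1$ with $n\leq m^c$ facets.

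Assume that no face of $P$ is an $\ell$-simplex. By Corollary
\pref{simplices-cor}(b), the number of vertices of $E$ is at least
$e^{(m-1)/\ell}>m^{ck}\geq n^{k-1}$. By part (c) of the same corollary, one of
them is a simple vertex of a $k$-dimensional face.
\eop

\para{main-ex}
Denote by $d(k)$ the smallest number such that every polytope of dimension at
least $d(k)$ has a $k$-face with a simple vertex.

{\bf Example:}
Let $P$ be the join of $p\geq1$ cubes of dimension $2p$; it has dimension
$2p^2+p-1$. Its faces are the joins $F=F_1*\dots*F_p$ of faces of these cubes.
If $v$ is a vertex of $F_1$, then $F/v=(F_1/v)*F_2*\dots*F_p$. This can be a
simplex only if $\dim F_i\leq1$ for $i\geq2$. Thus, a face with a simple vertex
has dimension at most $2p+2(p-1)=4p-2$. Taking $p=\lfloor(k+1)/4\rfloor$ for
$k\geq3$, we arrive at
\[
(k-2)^2/8\;\leq\;d(k)\;\leq\;C_\eps\,k^{4+\eps}.
\]

%
%
\section{The proof of the flag estimate}\label{flags}

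In this section we prove Theorem \pref{main-flags}. Both $\fl(Q)$ and $N_T(Q)$
are invariant under polarity, so we may assume that $Q$ has at most $e^x$
vertices. We construct a random $T$-chain whose successive quotients are
usually simplices. No single chain of this kind will be very likely, and
therefore there must be many of them.

\para{flags-test}
{\em A test for simplices:}\\
Let $R$ be a polytope of rank $r$, and let $A$ be a set of vertices of $R$. We
say that a flag $(F_0,\dots,F_r)$ is of the {\em first kind} if $F_1\notin A$,
and of the {\em second kind} if $F_{r-2}\vee a=R$ for some $a\in A$. Denote the
numbers of these flags by $\fl'$ and $\fl''$, respectively.

{\bf Lemma:}
{\em If $R$ is not a simplex, then $\fl(R)\leq r\,\fl'+r^2\fl''$.}

{\bf Proof:}
For $0<i<r$, let $\sigma_i$ be the involution on flags which replaces $F_i$ by
the other face lying strictly between $F_{i-1}$ and $F_{i+1}$. Given a flag
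$\Phi=(F_0,\dots,F_r)$, let $l\geq3$ be minimal such that $F_l$ is not a simplex.

Apply $\sigma_{l-1},\dots,\sigma_1$ to $\Phi$, in this order. By descending
induction on $i$, the new face of rank $i<l$ meets $F_{l-1}$ exactly in
$F_{i-1}$. Hence, the vertex $a$ of the new flag lies in $F_l$, but not in
$F_{l-1}$. If $a\notin A$, then we have reached a flag of the first kind.

Assume that $a\in A$. If $F_{l-1}$ were the only facet of $F_l$ missing $a$,
then $F_l$ would be a pyramid over a simplex. So there are at least two such
facets. They correspond to the vertices outside a facet of the polar polytope,
and these induce a connected graph. Thus $F_{l-1}$ shares a ridge $U$ of $F_l$
with another facet missing $a$. It follows that $U\vee a=F_l$.

Being a facet of the simplex $F_{l-1}$, the face $U$ omits exactly one of its
vertices, say the one lying in $F_i\setminus F_{i-1}$. Applying
$\sigma_i,\dots,\sigma_{l-2}$ to $\Phi$, in this order, we obtain a flag which
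contains $U,F_{l-1},F_l,\dots,F_r$. If $l<r$, then we apply $\sigma_l$ and
afterwards $\sigma_{l-1}$. The new face $U'$ of rank $l-1$ contains $U$ and is
not contained in $F_l$. Therefore $U'\vee a=F_{l+1}$. Repeating this step, we
end with a flag of the second kind.

Altogether, each flag is sent to one of the first kind by one of at most $r$
permutations of the set of flags, indexed by $l$, or to one of the second kind
by one of at most $r^2$ permutations, indexed by $(i,l)$.
\eop

\para{flags-walk}
{\em The random chain:}\\
Put $\beta:=\theta/T$ and $x_t:=(3/4)^tx$, so that $x_T=\theta x$. We start with
$y_{T+1}:=1$ and $u_{T+1}(G):=\fl(Q/G)$ for $G\leq Q$. For $t=T,\dots,1$ we
define, by descending induction on $G$,
\[
y_t:=y_{t+1}^{1-\beta}\,e^{-\beta x_t},\qquad
u_t(G):=u_{t+1}(G)^{1-\beta}+y_t\sum_{F\gtrdot G}u_t(F).
\]
Then $0<y_t\leq1$ and $u_t\geq u_{t+1}^{1-\beta}\geq1$. For $G\lessdot F$, we set
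\[
p_t(G,F):=\frac{y_t\,u_t(F)}{u_t(G)}\quad(t\leq T+1),\qquad
s_t(G):=\frac{u_{t+1}(G)^{1-\beta}}{u_t(G)}\quad(t\leq T).
\]
We have $s_t(G)+\sum_Fp_t(G,F)=1$ for $t\leq T$, and
$\sum_Fp_{T+1}(G,F)\leq1$. The definitions also give
\[
p_t(G,F)\,s_t(F)\;=\;s_t(G)\,e^{-\beta x_t}\,p_{t+1}(G,F)^{1-\beta}.
\tag{4}
\]

Now we walk upwards through the face lattice, starting at $G_0:=\emptyset$, in
$T$ phases. If we are at the face $G$ during phase $t$, then we step to
$F\gtrdot G$ with probability $p_t(G,F)$, and we end the phase with probability
$s_t(G)$. Denote by $G_t$ the face at which phase $t$ ends and the next one
begins.

If phase $t$ begins at $G$, then the probability that it follows a given flag of
$W/G$ and ends at $W$ equals
\[
y_t^{\,\rk W/G}\;u_{t+1}(W)^{1-\beta}\big/\,u_t(G).
\tag{5}
\]
In particular, once its two ends are fixed, the path is uniformly distributed.

Put $\eta:=1/(4T(m+1))$, and say that phase $t$ {\em ends well} if
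$s_t(G_t)\geq\eta$. Each phase visits at most $m+1$ faces. Hence, all phases end
well with probability at least $1-T(m+1)\eta=3/4$.

\para{flags-simplex}
{\em The quotients $G_t/G_{t-1}$:}\\
Let $\gamma:=e^{-\beta x_T/4}$. We fix $t$ and condition on $G_{t-1}=G$. If
$t\geq2$, then we assume that $s_{t-1}(G)\geq\eta$.

{\bf Lemma:}
{\em The probability that $G_t/G$ is not a simplex is at most
$12\,Tm^3\gamma$.}

{\bf Proof:}
If $t=1$, let $A$ be the set of all vertices of $Q$. If $t\geq2$, let
\[
A:=\big\{F\gtrdot G\,\big|\;p_t(G,F)\geq e^{-5x_{t-1}/4}\big\}.
\]
In both cases, $|A|\leq e^{5x_{t-1}/4}$. We estimate the probabilities of two
events.

(i) {\em The phase begins with a step to a face outside $A$.}
This can happen only for $t\geq2$. Summing (4), with $t-1$ in place of $t$, over
all $F\gtrdot G$, we get $\sum_Fp_t(G,F)^{1-\beta}\leq e^{\beta x_{t-1}}/\eta$.
Consequently,
\[
\sum_{F\notin A}p_t(G,F)\;\leq\;
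e^{-5\beta x_{t-1}/4}\,e^{\beta x_{t-1}}/\eta\;\leq\;\gamma/\eta.
\]

(ii) {\em The phase ends with two steps $U\lessdot B\lessdot W$ such that
$W=U\vee a$ for some $a\in A$.}
For a fixed face $U$, there are at most $2|A|$ such pairs $(B,W)$. By (4), the
probability of passing from $U$ through a given pair and stopping at $W$ is
\[
s_t(U)\,e^{-2\beta x_t}\big(p_{t+1}(U,B)\,p_{t+1}(B,W)\big)^{1-\beta}.
\]
The products in brackets sum to at most one. By H\"older's inequality, and since
$2x_t=3x_{t-1}/2$, the sum over the pairs in question is at most
\[
e^{-2\beta x_t}\,(2|A|)^\beta\;\leq\;2\,e^{-\beta x_{t-1}/4}\;\leq\;2\gamma.
\]
At most $m+1$ faces $U$ are visited, so (ii) has probability at most
$2(m+1)\gamma$.

Now we condition, in addition, on $G_t=W$, where $W/G$ is not a simplex. The
path is then a uniformly distributed flag of $W/G$. The elements of $A$ which
are contained in $W$ are vertices of $W/G$, and (i) and (ii) say that the flag
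is of the first or of the second kind, respectively. By Lemma \pref{flags-test},
the conditional probabilities $\pi',\pi''$ of these events satisfy
$1\leq m\pi'+m^2\pi''$. Summing over $W$, we see that the probability in the
lemma is at most $m\gamma/\eta+2m^2(m+1)\gamma\leq12\,Tm^3\gamma$.
\eop

\para{flags-count}
{\em Counting the chains:}\\
We choose $c_T$ so large that $m\geq2$ and $x\geq c_T\log m$ imply
\[
12\,T^2m^3\gamma\leq1/4
\qquad\mbox{and}\qquad
2\,m!\;\eta^{-1/\beta}\leq e^{\theta xm}.
\]
Call the chain $(G_1,\dots,G_T)$ {\em good} if every phase ends well and every
$G_t/G_{t-1}$ is a simplex. By \pref{flags-walk} and \pref{flags-simplex}, our
random chain is good with probability at least $1/2$.

Fix a good chain. Since its quotients are simplices, it arises from at most $m!$
walks. Multiplying the expressions (5), and using $y_t\leq1\leq u_t$, we find
that its probability is at most
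\[
m!\;\fl(Q/G_T)\big/\,u_1(\emptyset).
\]
The recursion for $u_T$ shows that $u_T(G_T)\geq e^{-\beta x_Tm}\,\fl(Q/G_T)$.
Together with $s_T(G_T)\geq\eta$, this yields
\[
\fl(Q/G_T)\;\leq\;\eta^{-1/\beta}\,e^{\theta xm}.
\]
Moreover, $(1-\beta)^T\geq1-\theta$ and $\fl(Q)\leq e^{xm}$ imply
\[
u_1(\emptyset)\;\geq\;\fl(Q)^{(1-\beta)^T}\;\geq\;\fl(Q)\,e^{-\theta xm}.
\]
Thus, each good chain has probability at most $e^{3\theta xm}/(2\fl(Q))$. There
are at most $N_T(Q)$ of them, and their probabilities add up to at least $1/2$.
This proves Theorem \pref{main-flags}.
\eop

%
%
\section{Applications}\label{appl}

\para{appl-perles}
If $F/G$ is a $k$-dimensional quotient of a $d$-polytope, then its {\em level}
$\dim G$ lies between $-1$ and $d-k-1$. Let $k\geq2$. The cube has no $k$-simplex
quotient of level $-1$, and the cross-polytope has none of level $d-k-1$. These
are the only levels which can be avoided.

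{\bf Theorem:}
{\em Let $k\geq2$, and let $P$ be a polytope of dimension $d\geq2\,d(k+1)$. Then,
for every $j=0,\dots,d-k-2$, there are faces $G\leq F$ of $P$ such that
$\dim G=j$ and $F/G$ is a $k$-simplex.}

{\bf Proof:}
Assume first that $d-j\geq d(k+1)$, and choose any face $G'$ of dimension $j-1$.
The polytope $P/G'$ has dimension $d-j$. Hence it has a $(k+1)$-face $F/G'$ with
a simple vertex $G/G'$, and $F/G$ is as required.

Otherwise, we have $j>d(k+1)$. Choose any face $E\leq P$ of dimension $j+k+2$.
The polar polytope of $E$ has a $(k+1)$-face with a simple vertex. This face
corresponds to a $j$-dimensional face $G\leq E$, and the vertex corresponds to a
facet $F$ of $E$ containing $G$. The quotient $F/G$ is polar to a $k$-simplex,
hence it is a $k$-simplex itself.
\eop

\para{appl-kalai}
Theorem \pref{main-thm} yields the cube--simplex conjecture whenever one simple
vertex of a face forces the others to be simple, too. This is the case, for
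instance, if every face is vertex transitive.

{\bf Corollary:}
{\em Let $k\geq3$, and let $P$ be a polytope such that the graph of each face is
regular. If $\dim P\geq d(k^32^{k-1})$, then $P$ has a $k$-dimensional face which
is a simplex or combinatorially a cube.}

{\bf Proof:}
There is a face of dimension $k^32^{k-1}$ with a simple vertex. Since its graph is
regular, it is a simple polytope. By Theorem A of \cite{DFGLZ}, every simple
polytope of this dimension has a $k$-simplex or a combinatorial $k$-cube as a
face.
\eop

%
%
\end{document}
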